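\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lema}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}
\newtheorem{nota}[teor]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Sy}{\mathfrak{S}_3}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Om}{\Omega}
\newcommand{\w}{\omega}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\title{The critical dimension in Bronshtein's conjecture\\
with applications to compartmental systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

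\begin{abstract}
Bronshtein conjectured that an almost periodic differential equation in $\R^d$ which is uniformly stable and dissipative has an almost periodic solution. This was known for $d\le3$ and for monotone systems. We prove the conjecture for $d\le 7$, and we disprove it for every $d\ge 8$ by means of smooth quasi-periodic equations. The positive part rests on a fixed point theorem for continuous actions of compact connected groups on compact retracts of $\R^7$. As an application, a closed, uniformly stable, almost periodic compartmental system with at most eight compartments has an almost periodic solution of each total mass, with no monotonicity assumption. This fails for nine compartments. We also give counterexamples among scalar neutral equations with any prescribed stable $D$-operator.
\end{abstract}

\noindent\textbf{Key words.} Non-autonomous dynamical systems, almost periodic solutions, uniform stability, compact transformation groups, neutral equations, compartmental systems

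\smallskip\noindent\textbf{AMS subject classifications.} 37B55, 34C27, 57S10, 34K40

\section{Introduction}\label{intro}
Since the work of Favard and Amerio, a central question about almost periodic differential equations has been which stability properties force the existence of an almost periodic solution. Uniform stability of a bounded solution makes its omega-limit set minimal and distal (see Sacker and Sell~\cite{SS} and Shen and Yi~\cite{SY}), but distality is weaker than almost periodicity. An order structure closes this gap. Jiang and Zhao~\cite{JZ} and Novo {\it et al.}~\cite{NOS} show that, for monotone systems with a separating property whose trajectories are all uniformly stable and relatively compact, the omega-limit sets are copies of the base. Mu\~noz-Villarragut {\it et al.}~\cite{MNO} obtain the same conclusion for neutral functional differential equations (NFDEs) with infinite delay, and apply it to compartmental systems.

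We ask how much survives when the order is removed. Bronshtein~\cite[Ch.~IV]{Bro} conjectured that at least one almost periodic solution remains: if
\begin{equation}\label{ode}
x'=f(t,x)\,,\qquad x\in\R^d,
\end{equation}
is almost periodic in $t$, uniformly stable and dissipative, then it has an almost periodic solution. For periodic equations this follows from fixed point theory for the period map, and stability is not needed. For almost periodic ones, dissipativity alone is insufficient even when $d=1$, as Fink and Frederickson~\cite{FF} showed. Results of Zhikov give the conjecture for $d\le3$ (see Levitan and Zhikov~\cite[Ch.~7]{LZ}) and for equations which are nonexpansive in a strictly convex norm~\cite{Zh}. Cheban~\cite{Ch}, to whom we refer for the history of the problem, proved it for monotone systems. To our knowledge it was open in every dimension $d\ge4$.

In this paper we settle the conjecture in all dimensions. {\em It is true for $d\le7$} (Theorem~\ref{positive}) {\em and false for $d\ge8$} (Theorem~\ref{negative}). The first result requires only continuity of the semiflow. The counterexamples are of class $C^\infty$ and quasi-periodic with two frequencies, and their solution operators are Lipschitz with a constant independent of time.

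Our starting point is a form of Zhikov's principle of the stationary point~\cite{LZ}. The limits of the solution operators yield a compact group acting on a compact retract of the phase space, and each fixed point of its identity component gives an almost periodic solution. The negative result is then short. We combine Oliver's fixed point free action of $SO(3)$ on the $8$-disk~\cite{Ol79} with a minimal cocycle built by the method of Anosov and Katok~\cite{AK}.

Most of the work lies in showing that a fixed point always exists in $\R^7$ (Theorem~\ref{fixed}). The retract need not be a manifold, the group need not be a Lie group, and the action is neither smooth nor defined outside the retract. Thus the tangent representations used in the smooth theory~\cite{Ol79} are not available. We replace them by an argument with linking numbers of three-dimensional orbits, related to the classical fact that $\RP^4$ does not embed in $\R^7$. It reduces the problem to the product of a connected abelian group and the symmetric group $\Sy$. For finite complexes, such groups are handled by Euler characteristics, as in Oliver~\cite{Ol75}. In our setting we obtain the required parity from controlled algebra, adapting the transfer of Bartels, L\"uck and Reich~\cite{BL,BLR}.

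We also return to the equations of~\cite{MNO}. For closed compartmental systems without delay, uniform stability guarantees an almost periodic solution of each total mass exactly when there are at most eight compartments. With delay, a single scalar equation suffices to lose all almost periodic solutions.

Section~\ref{prelim} fixes the dynamical and topological notions we use. Section~\ref{rotations} studies the restrictions that an embedding in $\R^7$ imposes on actions of rotation groups, and Section~\ref{fixedpoints} proves the fixed point theorem. Both halves of the solution of the conjecture are in Section~\ref{solutions}. Section~\ref{applications} contains the applications.

\section{Some preliminaries}\label{prelim}
Throughout the paper, $(t,\w)\mapsto\w{\cdot}t$ is a minimal flow on a compact metric space $\Om$ which is {\em almost periodic}, that is, equicontinuous. Given a nonempty closed convex set $C\subset\R^d$, we consider continuous skew-product semiflows
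\begin{equation}\label{skew}
\tau\colon\R^+\times\Om\times C\to\Om\times C\,,\qquad (t,\w,x)\mapsto(\w{\cdot}t,u(t,\w,x))\,.
\end{equation}
Equation~\eqref{ode} generates such a semiflow over the hull of $f$ under the usual standing assumptions: $f$ is almost periodic in $t$ uniformly on compact sets, and the equations in the hull have unique solutions, defined for all positive times. An almost periodic minimal set of $\tau$ provides an almost periodic solution of each of these equations.

The forward orbit of $(\w_0,x_0)$ is {\em uniformly stable} if for each $\ep>0$ there is a $\delta>0$ such that $s\ge0$ and $|x-u(s,\w_0,x_0)|\le\delta$ imply $|u(t,\w_0{\cdot}s,x)-u(t+s,\w_0,x_0)|\le\ep$ for all $t\ge0$. We will use the following result of~\cite{SS} and~\cite[Theorem~II.2.8]{SY}.

\begin{teor}\label{distal}
The omega-limit set of a relatively compact and uniformly stable forward orbit of~\eqref{skew} admits a flow extension which is minimal and distal.
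\end{teor}

A {\em compactum} will be a nonempty compact metric space of finite covering dimension. Group actions are continuous, and a compactum on which a compact group acts is given an invariant metric. We write $Y^H$ for the set of points fixed by $H$. For a compact Lie group, the slice theorem~\cite[II.5]{Br} says that each orbit is an equivariant retract of an invariant neighborhood. In particular, the isotropy groups of points near $x$ are conjugate to subgroups of that of $x$. An orbit contained in $\R^7$ has dimension at most $6$, by invariance of domain.

Cohomology is \v Cech cohomology, with coefficients in $\F_2$ unless otherwise stated. For a locally closed set $U\subset Y$, we denote by $\F_U$ the constant sheaf $\F_2$ on $U$ extended by zero.

\begin{defi}
A sheaf $\mathcal A$ of $\F_2$-vector spaces on a compactum $Y$ is {\em tame in degree $q$} if $H^q(K';\mathcal A)\to H^q(K;\mathcal A)$ has finite rank for all closed sets $K\subset\operatorname{int}K'$. It is {\em tame} if this holds for all $q$. The compactum $Y$ is {\em admissible} if $\F_Y$ is tame and $\widetilde H^*(Y)=0$.
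\end{defi}

Tameness of $\F_Y$ is the classical property of cohomological local connectedness~\cite[II.17]{BrS}. Direct summands of tame sheaves are tame. For closed $U$, the sheaf $\F_U$ is tame on $Y$ if and only if it is tame on $U$. Moreover, if the outer terms of a natural exact sequence $A(K)\to B(K)\to A'(K)$ have the finite rank property above, so does the middle one, as is seen by inserting a third set between $K$ and $K'$. Hence, if two sheaves in a short exact sequence are tame, so is the third.

A compact retract of $\R^d$ is admissible, because it is contractible and each inclusion $K\to K'$ as above factors through a compact polyhedron. If $Y$ is admissible, the continuity of \v Cech cohomology shows that
\begin{equation}\label{clc}
\begin{gathered}
\text{each closed neighborhood $K'$ of a point contains another one, $K$,}\\
\text{such that $\widetilde H^*(K')\to\widetilde H^*(K)$ is zero.}
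\end{gathered}
\end{equation}
In degree $0$ this says that $Y$ is locally connected. Thus $Y$ is a Peano continuum, and it is path connected and locally path connected. The next lemma belongs to Smith theory (see~\cite{Bo,BrS}); we recall the proof of its local part.

\begin{lema}\label{smith}
If a finite $2$-group acts on an admissible compactum $Y$, its fixed set is admissible.
\end{lema}
\begin{proof}
By induction it suffices to consider an involution $s$. Smith's theorem states that $Y^s$ is nonempty and acyclic. The direct image $\mathcal A$ of $\F_Y$ on the compactum $Y/s$ is tame. With $\mathcal B=(1+s)\mathcal A$, the sequence
\[0\to\mathcal B\to\mathcal A\to\mathcal B\oplus\F_{Y^s}\to0\]
is exact on stalks. Hence, if $\mathcal B$ is tame in degree $q+1$, then $\mathcal B$ and $\F_{Y^s}$ are tame in degree $q$. Cohomology vanishes in large degrees, and descending induction finishes the proof.
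\end{proof}

\section{Rotation groups in dimension seven}\label{rotations}
In this section $X\subset\R^7$ is an admissible compactum and $G=SO(3)$. Let $V\subset G$ be the group of diagonal matrices, which has order $4$ and is its own centralizer. Its normalizer is the octahedral group $O$, a maximal closed subgroup of $G$, and $O/V\cong\Sy$. Let $D_4\subset O$ be the dihedral group of order $8$ preserving the third coordinate axis, and let $D_8\supset D_4$ be the dihedral group of order $16$ with the same axis. We denote by $\sgn\colon D_4\to\{\pm1\}$ the character with kernel $V$, and we fix $s\in D_4\setminus V$.

\begin{lema}\label{odd}
Let $\zeta$ be the vector bundle $G\times_{D_4}(\so(3)\oplus\sgn)$ over $G/D_4$. Every continuous map from its sphere bundle to $\R^7\setminus\{0\}$ which is odd on the fibers has degree $1$ modulo $2$.
\end{lema}
\begin{proof}
Let $a\in H^1(G/D_4)$ be the class of the double cover $G/V\to G/D_4$. Let $G$ act by conjugation on the projective space $\RP^4$ of traceless symmetric $3\times3$ matrices. The cubic $\det$ vanishes transversally, exactly on the orbit of the line through $\operatorname{diag}(1,-1,0)$. This orbit is $G/D_4$, and $S^4\to\RP^4$ restricts to the above double cover. Since a cubic hypersurface is dual to the generator of $H^1(\RP^4)$, we get $a^3\ne0$.

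The bundle $G\times_{D_4}\so(3)$ is trivial, because $\so(3)$ is a representation of $G$. Thus the total Stiefel--Whitney class of $\zeta$ is $1+a$. The cohomology of the projective bundle $\mathbb P(\zeta)$ is therefore free over $H^*(G/D_4)$ on $1,w,w^2,w^3$, where the tautological class $w$ satisfies $w^4=aw^3$. Hence $w^6=a^3w^3\neq0$. An odd map induces a map $\mathbb P(\zeta)\to\RP^6$ with the same degree modulo $2$, and this map pulls the generator of $H^1(\RP^6)$ back to $w$. The result follows.
\end{proof}

Assume now that $G$ acts on $X$. For $x,y\in X$ in different orbits, let $L(x,y)\in\Z$ be the degree of the map
\[G\times G\to\R^7\setminus\{0\}\,,\qquad (g',g)\mapsto g'x-gy\,,\]
where the difference is taken in the ambient space.

\begin{lema}\label{link}
$L(x,y)=0$ for all $x,y\in X$ in different orbits.
\end{lema}
\begin{proof}
The function $L$ is locally constant and depends only on the two orbits. It vanishes if one of the points has infinite isotropy, since the map then factors through a manifold of dimension at most $5$. A point with infinite isotropy exists: by Lemma~\ref{smith}, the cyclic $2$-subgroups of $SO(2)$ have nonempty nested fixed sets, whose intersection is $X^{SO(2)}$. Take a path from this point to $Gx\cup Gy$ and stop it when it first meets that set. It deforms one of the two orbits to an orbit with infinite isotropy without meeting the other one.
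\end{proof}

The following result is the main restriction imposed by the dimension.

\begin{prop}\label{key}
If $x\in X^{D_4}$ has finite isotropy, then $X^V$ and $X^{D_4}$ coincide in a neighborhood of $x$.
\end{prop}
\begin{proof}
Assume the contrary. Points near $x$ have finite isotropy, and $X^V$ is locally path connected by Lemma~\ref{smith}. Take a short path in $X^V$ from $x$ to a point outside $X^{D_4}$, and replace $x$ by the last point of $X^{D_4}$ on it. We obtain a path $\gamma\colon[0,1]\to X^V$ such that $x=\gamma(0)$ has a finite isotropy group $H\supset D_4$ and $\gamma(v)\notin X^{D_4}$ for $v>0$. Put $\gamma(-v)=s\gamma(v)$, so that $k\gamma(v)=\gamma(\sgn(k)v)$ for $k\in D_4$.

Let $B\subset\so(3)$ be a small closed ball centered at $0$, such that $\xi\mapsto e^{2\xi}H$ embeds $B$ in $G/H$. We also require that $e^{2\xi}ke^{-2\xi}k^{-1}$ be a rotation of angle less than $2\pi/|H|$ for all $\xi\in B$ and $k\in V$. Let $\rho$ be the distance to the orbit $Gx$, for an invariant metric. The set $Gx\cap X^V$ is finite because $H$ and the normalizer of $V$ are finite. Hence $\rho\circ\gamma$ does not vanish identically near $0$. Stopping $\gamma$ when $\rho$ first reaches a sufficiently small positive value, and reparametrizing, we may assume that for all $v,v'\in[-1,1]$:
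\begin{itemize}
\item[(a)] $\rho(\gamma(v))<\rho(\gamma(1))$ if $|v|<1$;
\item[(b)] $e^{2\xi}\gamma(v')\ne\gamma(v)$ if $\xi\in\partial B$;
\item[(c)] $gx\neq\gamma(v)$ if $g\notin\exp(2\operatorname{int}B)H$;
\item[(d)] the isotropy group $H'$ of $\gamma(1)$ has order at most $|H|$.
\end{itemize}
We claim that
\begin{equation}\label{nosmall}
e^{2\xi}\gamma(-1)\neq\gamma(1)\quad\text{for each }\xi\in B\,.
\end{equation}
Otherwise $e^{2\xi}s\in H'$. Since $V\subset H'$ and $s$ normalizes $V$, the rotations $e^{2\xi}ke^{-2\xi}k^{-1}$ with $k\in V$ belong to $H'$, and they are trivial by (d). Thus $e^{2\xi}\in V$, so that $\xi=0$ and $s\in H'$. This contradicts $\gamma(1)\notin X^{D_4}$.

On the disk bundle $\Delta=G\times_{D_4}(B\times[-1,1])$ of $\zeta$ we define
\[\Psi_\lambda[g,\xi,v]=ge^{\xi}\gamma(-\lambda v)-ge^{-\xi}\gamma(v)\in\R^7,\qquad 0\le\lambda\le1\,.\]
These maps do not vanish on $\partial\Delta$. This follows from (b) if $\xi\in\partial B$, from (a) if $|v|=1$ and $\lambda<1$, and from~\eqref{nosmall} if $|v|=1$ and $\lambda=1$. Since $\Psi_1[g,-\xi,-v]=-\Psi_1[g,\xi,v]$, Lemma~\ref{odd} and homotopy invariance show that $\Psi_0|_{\partial\Delta}$ has degree $1$ modulo $2$.

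Next we compute this degree in another way. Consider the compact $7$-manifold
\[\Delta'=G/H\times\big(G\times_{D_4}[-1,1]\big)\,,\qquad\partial\Delta'=G/H\times G/V\,,\]
and the map $\Theta(g'H,[g,v])=g'x-g\gamma(v)$ on it. The formula $[g,\xi,v]\mapsto(ge^{\xi}H,[ge^{-\xi},v])$ embeds $\Delta$ in $\Delta'$, and $\Theta$ restricts to $\Psi_0$. By (c), $\Theta$ has no zeros on the closure of $\Delta'\setminus\Delta$, whose boundary modulo $2$ is $\partial\Delta+\partial\Delta'$. Hence the integer degree of $\Theta|_{\partial\Delta'}$ is odd. But this degree, multiplied by $4|H|$, equals $\pm L(x,\gamma(1))$, which contradicts Lemma~\ref{link}.
\end{proof}

As a consequence, the points with octahedral isotropy can be removed from $X^V$ without changing its cohomological properties.

\begin{prop}\label{remove}
Let $U=X^O\setminus X^G$. Then $Y=X^V\setminus U$ is an admissible compactum.
\end{prop}
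\begin{proof}
The points of $U$ have isotropy $O$. The three conjugates of $D_4$ in $O$ contain $V$ and generate $O$. Applying Proposition~\ref{key} to each of them, we see that $U$ is open in $X^V$.

Let $W=X^{D_4}\setminus X^{D_8}$. Since $O$ and $D_8$ generate a dense subgroup of $G$, we have $U=X^O\cap W$. Hence $U$ is open and closed in $W$, and $\F_U$ is a direct summand of $\F_W$. Consider the exact sequences
\[0\to\F_W\to\F_{X^{D_4}}\to\F_{X^{D_8}}\to0\,,\qquad 0\to\F_U\to\F_{X^V}\to\F_Y\to0\,.\]
By Lemma~\ref{smith} and the first one, $\F_W$ is tame and all its global cohomology groups vanish. The same is then true of $\F_U$, and the second sequence shows that $Y$ is admissible.
\end{proof}

We will also need to exclude large orbits when several rotation groups act together.

\begin{lema}\label{six}
An action of $S=SU(2)^r$ on $X$ has no orbit of dimension $6$.
\end{lema}
\begin{proof}
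A closed connected $6$-manifold $M\subset\R^7$ is orientable, and it is the common boundary of the two components of its complement. Let $I(M)$ be the bounded one. The winding number of $M$ is $\pm1$ around points of $I(M)$ and $0$ around points of the other component. By Alexander duality $\R^7\setminus X$ is connected, so $I(M)\subset X$ whenever $M\subset X$.

Assume that $M$ is an orbit, and fix $c\in I(M)$. The set $X'=X\setminus I(M)$ is compact, connected and invariant. The points of $X'$ whose orbits separate $c$ from infinity form a nonempty closed set. This set is also open. Indeed, a separating orbit $Sx$ has dimension $6$. For $x'$ near $x$, the equivariant retraction $Sx'\to Sx$ is then a finite covering, homotopic to the inclusion in $\R^7\setminus\{c\}$. So $Sx'$ has nonzero winding number around $c$. We conclude that every orbit in $X'$ has dimension $6$ and surrounds $c$.

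Let $x^*$ be a point of $X$ at maximal Euclidean distance from $c$. It is not interior to $X$, so it lies in $X'$. Put $M^*=Sx^*$. An orbit $M'\subset X'$ cannot lie outside $M^*$, because then $x^*\in I(M')\subset X$. Since also $I(M)\subset I(M^*)$, we obtain $X=M^*\cup I(M^*)$.

Let $X''=S^7\setminus I(M^*)$. The Mayer--Vietoris sequence of $S^7=X\cup X''$ shows that $H^q(X'')\to H^q(M^*)$ is onto for $0<q<6$. Moreover, $H^6(X'')=0$ by Alexander duality. Thus the products $H^q(M^*)\times H^{6-q}(M^*)\to H^6(M^*)$ vanish for $0<q<6$, and Poincar\'e duality shows that $M^*$ has the cohomology of $S^6$.

In particular $M^*=S/H$ has Euler characteristic $2$, so $H$ contains a maximal torus by the Hopf--Samelson theorem. Its identity component $H_0$ is then a product of circles and full factors, and $S/H_0=(S^2)^3$. It follows that $\pi_1(M^*)=H/H_0$ has order $8/2=4$. Hence $H^1(M^*)\ne0$, a contradiction.
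\end{proof}

\section{Fixed points of compact connected groups}\label{fixedpoints}
Proposition~\ref{remove} replaces an action of $SO(3)$ by an action of $\Sy$ with the same fixed points. We first find fixed points for $\Sy$ acting together with a connected abelian group. Since our spaces need not have cell structures, we approximate the action on a finite chain complex.

\begin{lema}\label{chains}
Let $Y$ be an admissible compactum of dimension $n$ and let $\ep>0$. There are $\delta>0$, a finite connected simplicial complex of dimension at most $n$, with chain complex $C_*$ over $\F_2$, and a point $y_\sigma\in Y$ for each simplex $\sigma$, with the properties below. Here a linear map $f\colon C_*\to C_*$ is said to {\em follow} an isometry $g$ of $Y$ if $d(y_{\sigma'},gy_\sigma)\le\ep$ whenever $\sigma'$ occurs in $f\sigma$.
\begin{itemize}
\item[\rm(i)] The boundary operator follows the identity.
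\item[\rm(ii)] Each isometry $g$ is followed by a chain map $p_g$ which induces the identity on $H_0(C_*)$ and zero on $H_q(C_*)$ for $q>0$.
\item[\rm(iii)] If $d(gg'y,g''y)\le\delta$ for all $y\in Y$, there is a chain homotopy between $p_gp_{g'}$ and $p_{g''}$ which follows $g''$.
\end{itemize}
\end{lema}
\begin{proof}
A Vietoris $q$-chain is a finite $\F_2$-combination of $(q+1)$-tuples of points of $Y$, and its mesh is the largest diameter of these tuples. Let $\mathcal C_q$ be the space of sequences of such chains with mesh tending to $0$. For $q=0$ we require the augmentation to be constant along the sequence. An element of $\mathcal C_q$ is {\em carried} by any set containing all its vertices.

Let $K\subset K'$ be closed sets such that $\widetilde H^q(K')\to\widetilde H^q(K)$ is zero. We claim that every reduced $q$-cycle of $\mathcal C_*$ carried by $K$ bounds a chain carried by $K'$. Let $V_\eta K$ be the complex of tuples in $K$ of diameter less than $\eta$, so that $\widetilde H^q(K)=\varinjlim\widetilde H^q(V_\eta K)$. The map $\widetilde H^q(V_\eta K')\to\widetilde H^q(V_{\eta/2}K')$ has finite rank, as is seen by moving vertices to a finite $\eta/4$-net. Hence $\widetilde H^q(V_\eta K')\to\widetilde H^q(V_\theta K)$ is zero for some $\theta>0$. By duality, reduced cycles in $K$ of mesh less than $\theta$ bound chains in $K'$ of mesh less than $\eta$. We apply this to the terms of the given sequence, with $\eta$ tending slowly to $0$, and fill the finitely many remaining terms by cones. This proves the claim.

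It follows that $H_q(\mathcal C_*)=0$ for $q>0$. By~\eqref{clc} and compactness, it also follows that for each $\eta>0$ all reduced cycles of degree at most $n$ carried by a sufficiently small ball bound in the concentric ball of radius $\eta$. Induction over skeleta, in at most $n+1$ steps, now gives the following for each $\eta>0$ and a suitable $\eta'>0$. Take a finite complex of dimension at most $n$, with points $y_\sigma$ such that $d(y_\sigma,y_{\sigma'})\le\eta'$ for all faces $\sigma'\subset\sigma$. Then:
\begin{itemize}
\item[(a)] there is an augmentation preserving chain map $j\colon C_*\to\mathcal C_*$ which carries each $\sigma$ into the $\eta$-ball about $y_\sigma$;
\item[(b)] two augmentation preserving chain maps which carry each $\sigma$ into the $\eta'$-ball about $y_\sigma$ are joined by a homotopy which carries $\sigma$ into the $\eta$-ball.
\end{itemize}

We take the nerve of a finite open cover of $Y$ of multiplicity at most $n+1$ and small mesh, with $y_\sigma$ in the intersection corresponding to $\sigma$, and we choose $j$ as in (a). Assign to each $y\in Y$ a member of the cover containing the ball about $y$ whose radius is a fixed Lebesgue number. This defines a chain map from Vietoris chains of small mesh to $C_*$. As $C_*$ is a finite set, taking limits along a free ultrafilter gives an augmentation preserving chain map $i\colon\mathcal C_*\to C_*$. It moves supports by at most the mesh of the cover.

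Put $p_g=i\,g\,j$. For a fine enough cover, (i) and (ii) hold, because $p_g$ preserves the augmentation and factors through $\mathcal C_*$. If $\delta$ is also small, the maps $g\,j\,i\,g'j$ and $g''j$ carry $\sigma$ into an arbitrarily small ball about $g''y_\sigma$. We apply (b) with the points $g''y_\sigma$ and compose the homotopy with $i$ to obtain (iii).
\end{proof}

We recall a special case of the algebraic thin $h$-cobordism theorem, stated in Bartels~\cite[\S2]{Ba} as a consequence of~\cite[Theorem~5.3]{BL}. Let a finite group $\Gamma$ act simplicially on a finite complex $\Sigma$, endowed with the $\ell^1$-metric, and let $R$ be a ring. A {\em geometric module} is a free $R\Gamma$-module with a finite basis $\{b_i\}$ and points $z_i\in\Sigma$; the element $\gamma b_i$ of its $R$-basis is located at $\gamma z_i$. A homomorphism is {\em $\ep$-controlled} if its nonzero matrix entries over $R$ join elements located at distance at most $\ep$. We denote by $E_{\mathcal F}\Gamma$ the classifying space for the family $\mathcal F$ of proper subgroups.

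\begin{teor}\label{thin}
Assume that $\Sigma^\Gamma=\emptyset$. There is an $\ep_0>0$ such that, if $f$ is an automorphism of a geometric module and both $f$ and $f^{-1}$ are $\ep_0$-controlled, then its class belongs to the image of the assembly map $H_1^\Gamma(E_{\mathcal F}\Gamma;\mathbf K_R)\to K_1(R\Gamma)$.
\end{teor}

Let $p\equiv7\pmod 8$ be a prime, $A=\langle a\rangle$ a cyclic group of order $p$, and $\Gamma=A\times\Sy$. Let $F$ be the field generated over $\F_2$ by the $p$-th roots of unity, and $R=F(t)$. The natural two-dimensional module $E$ of $\Sy=GL_2(\F_2)$ is absolutely simple and projective. For each character $\chi\colon A\to F^\times$, let $E_\chi$ be the projective $R\Gamma$-module $R\otimes E$ on which $A$ acts by $\chi$. Given an automorphism $f$ of a finitely generated projective $R\Gamma$-module $M$, we put
\begin{equation}\label{beta}
\beta(f)=\sum_\chi\chi(a)\,\ord_{t=0}\det\big(f\mid\Hom_{R\Gamma}(E_\chi,M)\big)\in F\,.
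\end{equation}
This defines a homomorphism $\beta\colon K_1(R\Gamma)\to(F,+)$. Only the parity of each order matters.

\begin{lema}\label{parity}
The homomorphism $\beta$ vanishes on the image of the assembly map.
\end{lema}
\begin{proof}
Since $2$ is a square modulo $p$ and $(p-1)/2$ is odd, $[F:\F_2]$ is odd. Hence $F$ contains no primitive cube root of unity.

We first check that $\beta$ vanishes on classes induced from a proper subgroup $H$, which we may take maximal. If $f$ is an automorphism of a free $RH$-module $M$, Frobenius reciprocity identifies the spaces in~\eqref{beta} with $\Hom_{RH}(E_\chi,M)$. There are three cases.
\begin{itemize}
\item If $H=\Sy$, the determinant does not depend on $\chi$, and $\sum_\chi\chi(a)=0$.
\item If $H=A\times\Z_2$, then $R\otimes E$ is free of rank one over $R\Z_2$. The space in question is the $\chi$-component of $M$, a free module over the commutative local ring $R\Z_2$. The determinant over $R$ is a norm from this ring, and therefore a square.
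\item If $H=A\times\Z_3$, the action of $\Z_3$ on $E$ makes the space a vector space over $F'(t)$, where $F'$ is the quadratic extension of $F$. The determinant is a norm from $F'(t)$, so its order at $t=0$ is even.
\end{itemize}
Clearly $\beta$ also vanishes on the image of $K_1(F\Gamma)$.

These classes generate a group containing the image of the assembly map. Indeed, for $Q=F$ or $Q=R$ the rings $QH$ are artinian and have no negative $K$-groups. The equivariant Atiyah--Hirzebruch spectral sequence gives an exact sequence, natural in $Q$,
\[\bigoplus_{H\in\mathcal F}K_1(QH)\to H_1^\Gamma(E_{\mathcal F}\Gamma;\mathbf K_Q)\to H_1^\Gamma\big(E_{\mathcal F}\Gamma;K_0(Q\,\cdot)\big)\to0\,,\]
whose last term is Bredon homology. Modulo its radical, $FH$ is a product of matrix algebras over finite fields $F''$, and each $F''\otimes_FR=F''(t)$ is a field. Thus $K_0(FH)\to K_0(RH)$ is an isomorphism, and the last term is the same for both rings. Every element of the middle group for $R$ is therefore the sum of an element coming from $F$ and one coming from the left-hand group.
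\end{proof}

\begin{teor}\label{ZS3}
Let $Z$ be a compact connected abelian group. Every action of $Z\times\Sy$ on an admissible compactum $Y$ has a fixed point.
\end{teor}
\begin{proof}
Assume that there is none. By the Peter--Weyl theorem, each orbit admits a nowhere zero equivariant map to a nontrivial irreducible representation. Extending these maps to $Y$, averaging, and using compactness, we obtain an equivariant map $Y\to W\setminus\{0\}$. Here $W$ is a finite-dimensional complex representation without nonzero fixed vectors.

Let $\chi_1,\dots,\chi_k$ be the nontrivial characters of $Z$ occurring in $W$. Since $Z$ is connected, they generate a free abelian group $\Lambda$. Choose a homomorphism $\ell\colon\Lambda\to\Z$ with all $\ell(\chi_j)\neq0$, and a prime $p\equiv7\pmod8$ dividing none of these integers. The group of roots of unity of $p$-power order is divisible. Hence $\chi\mapsto e^{2\pi i\ell(\chi)/p}$ extends to a homomorphism into it from the whole dual of $Z$. This is an element $z\in Z$ such that every $\chi_j(z)$ has order $p$ and $z^{p^l}\to1$ as $l\to\infty$.

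Letting $a$ act as $z$, we get an action of $\Gamma=A\times\Sy$ on $W$ without nonzero fixed vectors. Let $\Sigma$ be the barycentric subdivision of the boundary of a $\Gamma$-invariant convex polytope with $0$ in its interior. Then $\Sigma^\Gamma=\emptyset$, and radial projection gives a continuous map $\pi\colon Y\to\Sigma$.

Put $m=p^l$ and $\Gamma_l=\Z_m\times\Sy$, and let $g\mapsto\bar g$ be the projection onto $\Gamma$. For $g=(j,w)$ with $0\le j<m$, let $\varphi_g$ be the isometry $z^jw$ of $Y$. Then
\begin{equation}\label{control}
\pi(\varphi_gy)=\bar g\,\pi(y)\,,\qquad \varphi_g\varphi_{g'}\in\{\varphi_{gg'},\,z^m\varphi_{gg'}\}\,.
\end{equation}
Fix $\ep_1>0$, and take $\ep$ such that $\pi$ sends $\ep$-close points to $\ep_1$-close points. We apply Lemma~\ref{chains} and choose $l\ge1$ such that $z^m$ moves points by at most $\delta$.

Let $e\in\F_2\Sy$ be an idempotent with $\F_2\Sy\, e\cong E$. Since $m$ is odd, the product of $e$ and the sum of all elements of $\Z_m$ is an idempotent $\sum_ge_g\,g$ of $\F_2\Gamma_l$. Its image $\bar e\in\F_2\Gamma$ satisfies $R\Gamma\bar e\cong E_1$, where $1$ is the trivial character. Consider the complex of geometric modules $M_*=R\Gamma\otimes_{\F_2}C_*$, with $\gamma\otimes\sigma$ located at $\gamma\,\pi(y_\sigma)$, and the chain map
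\[P(\gamma\otimes c)=\sum_{g\in\Gamma_l}e_g\,\gamma\bar g\otimes p_{\varphi_{g^{-1}}}c\,.\]
By~\eqref{control} and Lemma~\ref{chains}, the boundary operator and $P$ are $\ep_1$-controlled, and there is an $\ep_1$-controlled homotopy from $P^2$ to $P$. The map $P$ induces right multiplication by $\bar e$ on $H_0(M_*)=R\Gamma$, and zero on the other homology groups.

It follows that $f=1+(t-1)P$ is a chain equivalence with homotopy inverse $1+(t^{-1}-1)P$, and that these maps and their homotopies are $\ep_1$-controlled. The standard contraction $h$ of the mapping cone of $f$ has entries which are fixed polynomials in these maps. Both the odd and the even part of the cone are the geometric module $\bigoplus_qM_q$. Thus $\partial+h$, from the odd part to the even part, is an automorphism $\hat f$ of this module, with inverse $(\partial+h)(1+h^2)^{-1}$. Since $h^{n+2}=0$ for $n=\dim Y$, both are $N\ep_1$-controlled, where $N$ depends only on $n$. For small $\ep_1$, Theorem~\ref{thin} and Lemma~\ref{parity} give $\beta(\hat f)=0$.

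On the other hand, apply the exact functor $\Hom_{R\Gamma}(E_\chi,\cdot)$. The determinant of $\hat f$ becomes the torsion of a self-equivalence of a finite complex of vector spaces, which is the alternating product of the determinants induced on homology. On homology, $f$ is multiplication by $t$ on the summand $R\Gamma\bar e\cong E_1$ and the identity on a complement. So the determinant is $t^{\pm1}$ for $\chi=1$ and $1$ for all other $\chi$. Hence $\beta(\hat f)=1$, a contradiction.
\end{proof}

We can now combine this result with those of Section~\ref{rotations}.

\begin{teor}\label{fixed}
Every action of a compact connected group on an admissible compactum $X\subset\R^7$, and in particular on a compact retract of $\R^7$, has a fixed point.
\end{teor}
\begin{proof}
A compact connected group is a quotient of a product $Z\times\prod_iS_i$, where $Z$ is compact, connected and abelian and the $S_i$ are simply connected compact simple Lie groups~\cite[Theorem~9.24]{HM}. By compactness of $X$, we may assume that there are finitely many factors $S_i$, each acting nontrivially.

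Each $S_i$ has a nontrivial orbit of dimension $k\le6$, on which it acts by isometries with finite kernel. Hence $\dim S_i\le k(k+1)/2\le21$. If $S_i\ne SU(2)$, its Lie algebra $\mathfrak s$ appears in the following table.
\[
\begin{array}{c|cccccc}
\mathfrak s&\mathfrak{su}(3)&\so(5)&\mathfrak g_2&\so(6)&\so(7)&\mathfrak{sp}(3)\\ \hline
\mathfrak h&\so(3)&\so(3)&\so(4)&\so(3)\oplus\so(3)&\so(3)\oplus\so(4)&\mathfrak{sp}(1)\oplus\so(3)\\
\dim\mathfrak s/\mathfrak h&5&7&8&9&12&15
\end{array}
\]
The second inclusion is the irreducible representation on $\R^5$, the last one is the tensor product, and the others are the usual symmetric pairs. In each case $\mathfrak h$ is a sum of copies of $\so(3)$ and acts irreducibly on $\mathfrak s/\mathfrak h$, so it is a maximal subalgebra.

A point fixed by the connected subgroup with Lie algebra $\mathfrak h$, but not by $S_i$, would have an orbit of dimension $\dim\mathfrak s/\mathfrak h$. Only the first case is compatible with the bound $6$. That orbit would be covered by the Wu manifold $SU(3)/SO(3)$, so its dual Stiefel--Whitney class $\bar w_2$ would be nonzero. However, $\bar w_2$ vanishes for a closed $5$-manifold topologically embedded in $\R^7$, by a theorem of Thom~\cite{Th}. Thus each $S_i$ can be replaced by a product of copies of $SU(2)$ with the same fixed set, and we may assume that the group is $Z\times S$ with $S=S_1\times\dots\times S_r=SU(2)^r$.

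Let $V_i\subset O_i$ be the preimages of $V\subset O$ in $S_i$. Starting from $X_0=X$, define
\[X_i=\{x\in X_{i-1}^{V_i}\mid\text{the isotropy group of $x$ in $S_i$ is not }O_i\}\,.\]
By induction, $X_i$ is admissible and invariant under $Z$, $O_1,\dots,O_i$ and $S_{i+1},\dots,S_r$. To see this, apply Lemma~\ref{smith} to the center of $S_i$ acting on $X_{i-1}$, and then Proposition~\ref{remove} to the action of $SO(3)$ on its fixed set. Hence $Z\times\Sy^{\,r}$ acts on $X_r$. Theorem~\ref{ZS3} provides a point $x\in X_r$ fixed by $Z$ and by the diagonal copy of $\Sy$.

The isotropy group of $x$ in $S$ contains $V_1\times\dots\times V_r$ and the diagonal of $O_1\times\dots\times O_r$. Under the group they generate, the $r$ summands of the Lie algebra of $S$ are irreducible and pairwise inequivalent. So the isotropy algebra is a sum of some of them, and $\dim Sx=3j$, where $j$ is the number of factors which move $x$. Lemma~\ref{six} gives $j\le1$. If exactly one factor $S_i$ moved $x$, then $x$ would be fixed by $O_i$, and its isotropy group in $S_i$ would be $O_i$ by maximality. This is impossible because $x\in X_i$. Therefore $x$ is fixed by $Z\times S$.
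\end{proof}

\section{Almost periodic solutions}\label{solutions}
We return to the semiflow~\eqref{skew}, and assume that for some $\w_0\in\Om$:
\begin{itemize}
\item[(S1)] the forward orbit of $(\w_0,x)$ is uniformly stable for each $x\in C$;
\item[(S2)] there is an $r>0$ such that $\limsup_{t\to\infty}|u(t,\w_0,x)|\le r$ for each $x\in C$.
\end{itemize}
These conditions follow from uniform positive stability and dissipativity, the hypotheses of the conjecture. The next result is essentially contained in the theory of Zhikov and Bronshtein~\cite{LZ,Bro}. We prove it in the form we need.

\begin{prop}\label{reduction}
Assume {\rm(S1)} and {\rm(S2)}. There are a compact retract $X$ of $C$ and a compact group $\mathcal G$ acting on $X$ with the following property: if $x\in X$ is fixed by the identity component $\mathcal G_0$, then $(\w_0,x)$ belongs to an almost periodic minimal set.
\end{prop}
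\begin{proof}
The maps $u(t,\w_0,\cdot)$, $t\geq 0$, are equicontinuous and bounded at each point. So they form a relatively compact set of self-maps of $C$ for the compact-open topology. Let $\mathcal E$ be the compact set of limit points of $(\w_0{\cdot}t,u(t,\w_0,\cdot))$ as $t\to\infty$. Its fibers $\mathcal E_\w$ are nonempty, and $f\in\mathcal E_\w$ implies $u(s,\w,f(\cdot))\in\mathcal E_{\w{\cdot}s}$ for $s\geq 0$. It follows that $\mathcal E_{\w_0}$ is a compact topological semigroup under composition. Such a semigroup contains an idempotent $e$ for which $\mathcal G=e\,\mathcal E_{\w_0}e$ is a compact group with identity $e$ (see~\cite{Nu}). This group acts on the retract $X=e(C)$, which is compact by (S2).

Let $x\in X$ be fixed by $\mathcal G_0$, and let $K$ be the omega-limit set of $(\w_0,x)$, with fibers $K_\w$. It contains $(\w_0,x)$ because $ex=x$, and it carries a minimal distal flow by Theorem~\ref{distal}. For $y\in K_{\w_0}$, the points $y$ and $ey$ of $K_{\w_0}$ have the same image under $e$, so they are proximal and therefore equal. Thus each $h\in\mathcal E_{\w_0}$ acts on $K_{\w_0}$ as the element $ehe$ of $\mathcal G$, and $K_{\w_0}=\mathcal E_{\w_0}x=\mathcal Gx$. This is a coset space of the profinite group $\mathcal G/\mathcal G_0$. Consequently, $K_{\w_0}$ and $Q=(K_{\w_0}\times K_{\w_0})/\mathcal G$ are totally disconnected.

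Each $f\in\mathcal E_\w$ maps $K_{\w_0}$ onto $K_\w$. Indeed, given $y\in K_\w$, choose $s_n\to\infty$ such that
\[\w{\cdot}s_n\to\w_0\,,\qquad u(s_n,\w,y)\to y'\in K_{\w_0}\,,\qquad u(s_n,\w,f(\cdot))\to h\in\mathcal E_{\w_0}\,.\]
Then $y'=hy''$ for some $y''\in K_{\w_0}$, and distality yields $y=fy''$.

Hence $(\w,f,y_1,y_2)\mapsto(\w,fy_1,fy_2)$ is a continuous surjection from $\mathcal E\times K_{\w_0}\times K_{\w_0}$ onto the fiber product $K\times_\Om K$. Suppose that $(fy_1,fy_2)=(f'y_1',f'y_2')$ with $f,f'\in\mathcal E_\w$. Passing to a limit as above gives $(hy_1,hy_2)=(h'y_1',h'y_2')$ with $h,h'\in\mathcal E_{\w_0}$, so $(y_1,y_2)$ and $(y_1',y_2')$ have the same class in $Q$. By compactness, this class defines a continuous map $\Pi\colon K\times_\Om K\to Q$. It takes different values at a diagonal and at a nondiagonal point.

Assume that the flow on $K$ is not equicontinuous. Then there are $\ep>0$, points $k_n,k_n'\in K$ with $d(k_n,k_n')\to0$, and times $t_n$ with $d(k_n{\cdot}t_n,k_n'{\cdot}t_n)\ge\ep$. Consider the orbit segments of $(k_n,k_n')$ between the times $0$ and $t_n$. A subsequence converges in the Hausdorff metric to a connected set, which lies in $K\times_\Om K$ because the base is equicontinuous. This set contains a diagonal and a nondiagonal point. But $\Pi$ is constant on it, since $Q$ is totally disconnected. This contradiction shows that $K$ is almost periodic.
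\end{proof}

\begin{teor}\label{positive}
If $d\le7$ and {\rm(S1)} and {\rm(S2)} hold, then the semiflow~\eqref{skew} has an almost periodic minimal set. In particular, Bronshtein's conjecture is true for $d\le 7$.
\end{teor}
\begin{proof}
The closed convex set $C$ is a retract of $\R^7$, and so is the set $X$ of Proposition~\ref{reduction}. By Theorem~\ref{fixed}, $\mathcal G_0$ has a fixed point in $X$.
\end{proof}

\begin{nota}
Hypothesis (S2) makes $X$ compact, which is essential in Section~\ref{fixedpoints}. We do not decide whether mere boundedness of the solutions suffices for $4\le d\le7$. Nor do we assert that the minimal set is a copy of the base.
\end{nota}

We turn to the counterexamples. Let $\T=\R/\Z$, $G=SO(3)$, and $\theta{\cdot}t=\theta+t(1,\alpha)$ on $\T^2$. The next lemma is known, and analytic examples were obtained by Eliasson~\cite{El}. We include a short proof by the method of~\cite{AK}.

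\begin{lema}\label{cocycle}
There are $\alpha\in\R\setminus\mathbb Q$ and $A\in C^\infty(\T^2,\so(3))$ such that the flow on $\T^2\times G$ defined by $g'=A(\theta{\cdot}t)\,g$ is minimal.
\end{lema}
\begin{proof}
For $B\in C^\infty(\T^2,G)$ put $A_{\alpha,B}=(\partial_1B+\alpha\,\partial_2B)B^{-1}$. Let $\mathcal P$ be the closure of the set of pairs $(\alpha,A_{\alpha,B})$ in $\R\times C^\infty(\T^2,\so(3))$. Given a nonempty open set $U\subset\T^2\times G$, the pairs for which every orbit meets $U$ form an open subset of $\mathcal P$, by compactness. By Baire's theorem it suffices to show that this subset is dense, since minimality forces $\alpha$ to be irrational.

It is enough to approximate the pairs $(p/q,A_{p/q,B})$. Choose a nonempty open set $U'\subset\T^2$ and a ball $U''\subset G$ such that $(\theta,B(\theta)g)\in U$ for $\theta\in U'$ and $g\in U''$. Let $b\colon\T\to G$ be a smooth loop so dense that all its right translates meet $U''$, and put
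\[B_n(\theta)=B(\theta)\,b\big(n(q\theta_2-p\theta_1)\big)\,.\]
Then $A_{p/q,B_n}=A_{p/q,B}$. For large $n$, the argument of $b$ takes all values on $U'$, so each graph $\{(\theta,B_n(\theta)g_0)\mid\theta\in\T^2\}$ meets $U$. For irrational $\alpha$, every orbit of $(\alpha,A_{\alpha,B_n})$ is dense in one of these graphs. Letting $\alpha\to p/q$ with $n$ fixed finishes the proof.
\end{proof}

\begin{teor}\label{negative}
For each $d\ge8$ there are $f\in C^\infty(\T^2\times\R^d,\R^d)$ and $c>0$ such that the solutions of
\begin{equation}\label{counter}
x'=f(\theta{\cdot}t,x)\,,\qquad\theta\in\T^2,
\end{equation}
have the following properties:
\begin{itemize}
\item[\rm(i)] $|u(t,\theta,x)-u(t,\theta,y)|\le c\,|x-y|$ for all $t\ge0$, $\theta\in\T^2$ and $x,y\in\R^d$;
\item[\rm(ii)] $\limsup_{t\to\infty}|u(t,\theta,x)|\le1$ for all $\theta$ and $x$;
\item[\rm(iii)] no equation of the family has an almost periodic solution.
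\end{itemize}
In particular, Bronshtein's conjecture is false for $d\ge8$.
\end{teor}
\begin{proof}
Oliver~\cite{Ol79} constructed a smooth action of $G$ on the closed $8$-disk without fixed points. Multiplying by a disk with the trivial action and rounding corners, we get such an action on the closed Euclidean unit ball of $\R^d$. By the equivariant collar theorem and the uniqueness of collars, we may assume that $g(\lambda x)=\lambda\,gx$ for $|x|=1$ and $\lambda\le1$ close to $1$. The same formula for $\lambda>1$ extends the action smoothly to $\R^d$. The extension has no fixed points, and the maps $x\mapsto gx$ have a common Lipschitz constant $c$.

Let $\mu$ be a smooth nondecreasing function, equal to $0$ on $[0,1]$, positive on $(1,\infty)$ and equal to $1$ on $[2,\infty)$. The vector field $-\mu(|x|)\,x$ is $G$-invariant, and it is the negative gradient of a convex function. So its flow $\psi_t$ commutes with $G$ and is nonexpansive for $t\ge0$. With $\alpha$ and $A$ as in Lemma~\ref{cocycle}, we define
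\begin{equation}\label{field}
f(\theta,x)=\frac{d}{ds}\Big|_{s=0}e^{sA(\theta)}x-\mu(|x|)\,x\,,
\end{equation}
where the first term refers to the above nonlinear action. Then $u(t,\theta,x)=g(t,\theta)\,\psi_t(x)$, where $g'=A(\theta{\cdot}t)\,g$ and $g(0,\theta)=1$. This gives (i) and (ii).

The norm of a solution decreases strictly outside the unit ball. Hence an almost periodic solution lies in the ball and has the form $g(t,\theta)\,x$. By Lemma~\ref{cocycle}, the closure of its orbit in $\T^2\times\R^d$ is $\T^2\times Gx$. The closure of an almost periodic orbit is homeomorphic to a compact connected abelian group, so this manifold would be a torus. Its dimension exceeds $2$ because $x$ is not fixed. But its fundamental group has rank $2$, since $\pi_1(Gx)$ is finite. This contradiction proves (iii).
\end{proof}

\section{Compartmental systems and neutral equations}\label{applications}
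We first consider a closed system of $m$ compartments with instantaneous transport,
\begin{equation}\label{comp}
z_i'=\sum_{j\ne i}\big[g_{ij}(\w{\cdot}t,z)-g_{ji}(\w{\cdot}t,z)\big]\,,\qquad i=1,\dots,m\,.
\end{equation}
The flow of material $g_{ij}$ from compartment $j$ to compartment $i$ may depend on the whole state, and no monotonicity is imposed. We assume that:
\begin{itemize}
\item[(C1)] each $g_{ij}\colon\Om\times\R^m_+\to\R^+$ is continuous, locally Lipschitz in $z$ uniformly in $\w$, and vanishes when $z_j=0$;
\item[(C2)] all forward orbits in $\Om\times\R^m_+$ are uniformly stable.
\end{itemize}

\begin{teor}\label{compartments}
If $m\le8$ and {\rm(C1)} and {\rm(C2)} hold, then each system~\eqref{comp} has an almost periodic solution of total mass $M$ for every $M>0$. For each $m\ge9$ there is a quasi-periodic family satisfying {\rm(C1)} and {\rm(C2)}, with $g_{ij}\ge z_j/m$ for all $i\ne j$, whose only almost periodic solution is zero.
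\end{teor}
\begin{proof}
The simplex $\{z\in\R^m_+\mid\sum_iz_i=M\}$ is positively invariant and has dimension $m-1$. The first statement follows from Theorem~\ref{positive}.

Let $d=m-1\ge8$. We identify the hyperplane $\sum_iz_i=1$ with $\R^d$ by a similarity, so that the barycenter is the origin and the ball of radius $4$ lies in the open simplex. Multiply the first term of~\eqref{field} by a smooth function of $|x|$ which equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$. In the coordinates $z$, the new field has components $1/m-z_i+w_i(\theta,z)$, where $\sum_iw_i=0$ and $w$ is supported in the ball of radius $3$. Let $b\ge0$ be smooth, supported in the ball of radius $4$, and sufficiently large on that of radius $3$. The functions
\[g_{ij}(\theta,z)=\frac{z_j}m+\frac{w_i(\theta,z)-w_j(\theta,z)}{2m}+b(z)\ \ge\ \frac{z_j}{m}\]
realize this field in the form~\eqref{comp} on the simplex of mass $1$. We extend them to $\R^m_+$ as homogeneous functions of degree one, so that (C1) holds.

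All solutions of mass $1$ enter the ball of radius $2$ within a fixed time, and from then on they solve~\eqref{counter}. Hence none of them is almost periodic, and the solution operators on the simplex have a common Lipschitz constant. By homogeneity, no nonzero solution is almost periodic and the solution operators on $\R^m_+$ also have a common Lipschitz constant. This gives (C2).
\end{proof}

Finally, we show that delay removes any restriction on the number of equations. Let $BU$ be the space of bounded and uniformly continuous real functions on $(-\infty,0]$. Let $D\colon BU\to\R$ be a stable linear operator satisfying hypotheses (D1)--(D3) of~\cite{MNO}, for instance $Dx=x(0)$. We use two results of~\cite[Theorems~3.6 and~3.8]{MNO}. First,
\begin{equation}\label{Dbound}
|z(t)|\le c_0(t)\,\|z_0\|_\infty+k_0\sup_{0\le s\le t}|Dz_s|\,,\qquad t\ge0\,,
\end{equation}
for a constant $k_0$ and a function $c_0$ tending to $0$. Second, $(\widehat Dx)(s)=Dx_s$ defines an isomorphism of $BU$, and both $\widehat D$ and $\widehat D^{-1}$ are uniformly continuous on bounded sets for the metric of the compact-open topology.

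\begin{teor}\label{neutral}
There is a function $F\colon\T^2\times BU\to\R$, globally Lipschitz in its second variable and continuous on bounded sets for the compact-open topology, such that the scalar quasi-periodic NFDEs
\[\frac d{dt}Dz_t=F(\theta{\cdot}t,z_t)\,,\qquad\theta\in\T^2,\]
have no almost periodic solution, although all their solutions are ultimately bounded by a common constant and uniformly stable. Stability holds for the norm and, on bounded sets, for the compact-open metric.
\end{teor}
\begin{proof}
Let $u=(u_1,\dots,u_8)$ be the solution operator of~\eqref{counter} with $d=8$. Put $t_k=k/9$, and choose smooth functions $b_1,\dots,b_8$ with compact support in $(0,1)$ such that $b_k(t_l)=\delta_{kl}$. For $\theta\in\T^2$, let $s\in[0,1)$ represent $\theta_1$. We define $\ell(s,x)\in\R^8$ and $F_0$ by
\begin{align*}
\ell_k(s,x)&=x(t_k-s-1)-e^{-t_k}\,x(-s-1)\,,\\
F_0(\theta,x)&=-x(0)+\sum_{k=1}^8\big(b_k'(s)+b_k(s)\big)\,u_k\big(1,\theta{\cdot}(-s-1),\ell(s,x)\big)\,.
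\end{align*}
The function $F_0$ is continuous, is globally Lipschitz in $x$, and depends only on $x|_{[-2,0]}$.

Let $y$ solve $y'(t)=F_0(\theta{\cdot}t,y_t)$, and let $T\in[0,1)$ be the time at which the first coordinate of $\theta{\cdot}T$ vanishes. Put $v^n_k=y(T+n+t_k)-e^{-t_k}y(T+n)$. Integrating over successive unit intervals, we obtain for $n\ge0$ and $0\le s\le1$
\[y(T+n+s)=e^{-n-s}\,y(T)+\sum_{k=1}^8b_k(s)\,v^n_k\,,\qquad v^n=u(n,\theta{\cdot}T,v^0)\,.\]
By Theorem~\ref{negative}, the solutions are ultimately bounded by a common constant. Using also Gronwall's inequality on $[0,2]$, we find a constant $c'$ such that any two solutions satisfy
\[\sup_{t\ge0}|y(t)-\tilde y(t)|\le c'\sup_{-2\le t\le0}|y(t)-\tilde y(t)|\,.\]
If $y$ were almost periodic, so would be the sequence $(\theta{\cdot}(T+n),v^n)$. Then $n+s\mapsto u(s,\theta{\cdot}(T+n),v^n)$ would be an almost periodic solution of an equation~\eqref{counter}, which is impossible.

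Now put $F(\theta,x)=F_0(\theta,\widehat Dx)$. The change of variables $y(t)=Dz_t$ takes the neutral family to the retarded one, and it sends almost periodic solutions to almost periodic solutions. Ultimate boundedness follows from~\eqref{Dbound} applied from a large initial time, and the remaining statements follow from the properties of $\widehat D$.
\end{proof}

Thus, if the order hypotheses are dropped from the 1-covering theorem for NFDEs~\cite[Theorem~4.6]{MNO}, it can happen that no minimal set is almost periodic, whatever the stable operator $D$.

\end{document}
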